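\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

\title{Sharp bounds for spherical codes and lines with $k$ angles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Keevash and Sudakov proved that a set of unit vectors in $\R^d$ with pairwise inner products in $[-1,-\beta]\cup A$, where $|A|=k$, has size $O_{k,\beta}(d^k)$. We find the optimal leading constant. For all $k\ge1$ and $0<\beta<1$, the largest possible size, over all $A$, is
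\[
\Bigl(\max\Bigl\{\Bigl\lceil\frac1\beta\Bigr\rceil,\ 2^k\Bigl\lfloor\frac{1+1/\beta}{k+1}\Bigr\rfloor\Bigr\}+o(1)\Bigr)\binom dk .
\]
For fixed $A$ we improve the bound of Balla, Dr\"axler, Keevash and Sudakov by a factor $k!\,(k-1)!$, which is best possible, and show that order $d^k$ requires divisibility conditions of Deza--Erd\H os--Frankl type. We also determine the exact maximum number of lines with $k$ fixed angles in all large dimensions, with the unique extremal angles and configuration. For two angles the maximum is $2(d-1)(d-2)$.
\end{abstract}

\section{Introduction}

An \emph{$L$-code} is a set of unit vectors in which the inner product of any two distinct vectors lies in $L$. Let $N_L(d)$ be the largest size of an $L$-code in $\R^d$. For $0<\beta<1$ put
\[
N_{k,\beta}(d)=\max_{|A|\le k}N_{[-1,-\beta]\cup A}(d).
\]
The maximising set $A$ may depend on $d$.

\subsection*{Previous results}

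Bukh \cite{Bukh} proved that $N_{1,\beta}(d)=O_\beta(d)$. Confirming his conjecture, Keevash and Sudakov \cite{KS} proved that
\begin{equation}\label{eq:KS}
N_{k,\beta}(d)\le f_k(\beta)\,d^k\qquad(k\ge0,\ d\ge1),
\end{equation}
where one may take $f_k(\beta)=2^{\beta^{-2^{O(k^2)}}}$. This was published as the first part of \cite[Theorem 1.4]{BDKS}. There Balla, Dr\"axler, Keevash and Sudakov also proved that, if $L=[-1,-\beta]\cup\{\alpha_1,\dots,\alpha_k\}$ with $0\le\alpha_1<\dots<\alpha_k<1$ \emph{fixed}, then
\begin{equation}\label{eq:BDKS}
N_L(d)\le 2^k(k-1)!\,\bigl(1+\lfloor\alpha_1/\beta\rfloor\bigr)\,d^k+o(d^k).
\end{equation}
(We quote the bound in the form given in \cite{LSZ}.) They showed that it can be attained up to a factor depending on $k$.

Much more is known for $k=1$. Lepsveridze, Saatashvili and Zhao \cite{LSZ} determined when \eqref{eq:BDKS} is tight in that case, and pointed to $k\ge2$ as an open direction. For lines with one fixed angle, it was proved in \cite{BDKS} that the maximum for large $d$ is $2d-2$, attained only at the angle $\arccos(1/3)$. Jiang, Tidor, Yao, Zhang and Zhao \cite{JTYZZ} then found the asymptotics for every angle.

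For $k\ge2$, the bounds \eqref{eq:KS} and \eqref{eq:BDKS} are the best general bounds that we know of, for codes and for lines. Ganzhinov and Sz\"oll\H osi \cite{GS} constructed $2(d-1)(d-2)$ lines with the two angles $\arccos(1/5)$ and $\arccos(3/5)$. Tricot \cite{Tricot} classified the largest systems with these two angles for $7\le d\le10$.

\subsection*{New results}

Our main theorem gives the optimal leading constant in \eqref{eq:KS}.

\begin{theorem}\label{thm:main}
For every $k\ge1$ and $0<\beta<1$,
\[
\lim_{d\to\infty}\frac{N_{k,\beta}(d)}{\binom dk}
=\max\left\{\left\lceil\frac1\beta\right\rceil,\ 2^k\left\lfloor\frac{1+1/\beta}{k+1}\right\rfloor\right\}.
\]
In particular $N_{k,\beta}(d)\le(1+1/\beta+o(1))\,(2d)^k/(k+1)!$.
\end{theorem}

For fixed inner products we obtain the sharp form of \eqref{eq:BDKS}.

\begin{theorem}\label{thm:fixed}
Fix $k\ge2$, $0<\beta<1$ and $0\le\alpha_1<\dots<\alpha_k<\alpha_{k+1}=1$. Put $L=[-1,-\beta]\cup\{\alpha_1,\dots,\alpha_k\}$, $g_i=\alpha_{i+1}-\alpha_i$ and $p=1+\lfloor\alpha_1/\beta\rfloor$. Then $N_L(d)=o(d^k)$ unless $g_{i+1}/g_i$ is an integer for every $1\le i<k$. If these ratios are integers, then
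\[
N_L(d)\le p\,(2d)^k\prod_{i=1}^k\frac{g_i}{1-\alpha_i}+o(d^k)\le (2^kp+o(1))\binom dk .
\]
For every $k\ge2$ and $p\ge1$ there is such an $L$ for which the last bound is attained.
\end{theorem}

For example, an integral lattice of rank $d$ has at most $(2^k+o(1))\binom dk$ vectors of squared length $k$, and $\Z^d$ attains this. (See \cite{RS} for the connection between such counts and spherical codes.)

For lines we obtain an exact result. Let
\[
Z_k(d)=\Bigl\{(z_0,\sqrt2z_1,\dots,\sqrt2z_{d-1}):\ z\in\Z^d,\ z_0^2+2z_1^2+\dots+2z_{d-1}^2=2k+1\Bigr\}
\]
and $M_k(d)=|Z_k(d)|/2$. Since $z_0$ is odd, all inner products in $Z_k(d)$ are odd integers. So $Z_k(d)$ spans $M_k(d)$ lines whose angles have cosines among $\frac1{2k+1},\frac3{2k+1},\dots,\frac{2k-1}{2k+1}$. We have $M_k(d)=2^k\binom{d-1}k$ for $k\le3$, and $M_k(d)=2^k\binom{d-1}k+O(d^{k-3})$ in general. For $k=2$ this is the configuration of \cite{GS}.

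\begin{theorem}\label{thm:lines}
Fix $k\ge2$ and $0\le\alpha_1<\dots<\alpha_k<1$. Let $\ell(d)$ be the maximum number of lines through the origin of $\R^d$ whose pairwise angles have cosines in $\{\alpha_1,\dots,\alpha_k\}$.
\begin{enumerate}
\item[(a)] If $\alpha_i=\frac{2i-1}{2k+1}$ for all $i$, then for all large $d$ we have $\ell(d)=M_k(d)$, and the lines spanned by $Z_k(d)$ form the only extremal system up to isometry.
\item[(b)] Otherwise $\limsup_{d\to\infty}\ell(d)/\binom dk<2^k$. In particular $\ell(d)<M_k(d)$ for all large $d$.
\end{enumerate}
\end{theorem}

All three theorems concern large $d$. We do not give explicit thresholds, and we use \eqref{eq:KS} as an input.

\subsection*{Method}

We split a code into boundedly many \emph{blocks}, each lying close to a hyperplane. The main new step is a structure theorem (Theorem \ref{thm:structure}). Apart from one degenerate case, a block of size $\Omega(d^k)$ has at most $(2+o(1))d$ \emph{atoms}, and almost every point is approximately the centre of the block plus a sum of $r\ge k$ orthogonal atoms. Thus a large code resembles a signed set system.

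The combination of Ramsey's theorem with projection comes from \cite{Bukh,KS}. The use of the trace inequality for these codes comes from \cite{BDKS}, and block decompositions for $k=1$ appear in \cite{BDKS,LSZ}. Atoms play the role of the sunflower kernels of Deza, Erd\H os and Frankl \cite{DEF}.

\section{Preliminaries}

Besides \eqref{eq:KS} we use the following known facts.

\begin{enumerate}
\item[(F1)] If $Q$ is a polynomial of degree $j$ and $S\subset\R^d$ is finite, then the matrix $(Q(\ip xy))_{x,y\in S}$ has rank at most $\binom{d+j}j$, since its rows are polynomials of degree at most $j$ in $y$. Hence an $A$-code in $\R^d$ with $|A|\le j$ has at most $\binom{d+j}j$ points \cite{DGS}.
\item[(F2)] Every real square matrix $M$ satisfies $(\tr M)^2\le\rank(M)\sum_{x,y}M(x,y)^2$. (Apply Cauchy--Schwarz to $\tr M=\tr PM$, where $P$ is the orthogonal projection onto the column space.)
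\item[(F3)] For all $s,t$ there is $c>0$ with the following property. Every $s$-colouring of the pairs of a sufficiently large $n$-set has disjoint sets $X,Y$ with $|X|=t$ and $|Y|\ge cn$, such that all pairs inside $X$ and all pairs between $X$ and $Y$ have the same colour \cite[Section 5.1]{BDKS}.
\item[(F4)] Fix integers $0\le l_1<\dots<l_s<r$. A family of $r$-subsets of an $n$-set with pairwise intersection sizes in $\{l_1,\dots,l_s\}$ has $O(n^s)$ members. It has $O(n^{s-1})$ members unless $(l_2-l_1)\mid(l_3-l_2)\mid\dots\mid(r-l_s)$ \cite{DEF}.
\end{enumerate}

For a finite set $S$ of vectors let $\mu(S)=\min\{|v|^2:v\in\conv S\}$.

\begin{lemma}\label{lem:cap}
Let $j\ge0$, $\eta>0$ and $\tau\in\R$. Let $S\subset\R^d$ be a finite set of unit vectors with $\mu(S)\ge\tau$. Suppose that at most $j$ numbers greater than $\tau-\eta$ occur as inner products of distinct points of $S$. Then $|S|=O_{j,\eta}(d^j)$.
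\end{lemma}

\begin{proof}
We may assume that $\eta<1$ and that $|S|$ is large. Give one colour to all pairs with inner product at most $\tau-\eta$, and colour the other pairs by their inner products. Apply (F3) with $t=\lceil8/\eta\rceil$, and let $z$ be the mean of $X$. The first colour would give $|z|^2\le\tau-\eta+2/t<\tau$. So the colour is a number $\alpha$, and
\begin{equation}\label{eq:z}
\ip yz=\alpha\quad(y\in Y),\qquad |z|^2\le\alpha+2/t.
\end{equation}
All $y\in Y$ have the same orthogonal projection $z'$ onto the span of $z$. Put $\sigma=|z'|^2$. Then $\sigma<1$, as $|Y|\ge2$. Since $|z|^2\ge\tau$, we also have
\[
\sigma\ge2\ip{z'}z-|z|^2\ge\alpha-2/t\ge\tau-4/t\ge\tau-\eta/2.
\]
The unit vectors $(y-z')/\sqrt{1-\sigma}$ have inner products $(\ip y{y'}-\sigma)/(1-\sigma)$. Apart from at most $j$ values, these are at most $-\eta/2$. By \eqref{eq:KS}, $|Y|\le f_j(\eta/2)d^j$.
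\end{proof}

\paragraph{Conventions.}
From now on $d$ tends to infinity along some sequence, and all objects may depend on $d$ unless they are called fixed. The integer $k$ is fixed. Statements are meant for all large $d$ in the sequence. For numbers or vectors, $u\approx v$ means $|u-v|=o(1)$. All estimates are uniform in the points and subsets involved. Note that an estimate proved for every sequence of choices is automatically uniform, since we may make the worst choice for each $d$.

\begin{definition}
A \emph{$k$-system}, where $k\ge1$, is a sequence of $([-1,\theta]\cup\{\alpha_1,\dots,\alpha_k\})$-codes $S\subset\R^d$ such that each of $\alpha_1<\dots<\alpha_k<1$ converges, $a:=\lim\alpha_1\ge0$, and $\theta<a$ is fixed. It is a \emph{block} with \emph{centre} $c$ if $|c|^2\approx a$ and $\ip xc\approx a$ for all $x\in S$.
\end{definition}

We use the following notation for a $k$-system. Let $m$ be the number of indices $i$ with $\lim\alpha_i=a$, and put
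\[
b=1-a,\qquad D=d^{k-m},\qquad \eps_0=\max_i|\alpha_i-\lim\alpha_i|+d^{-1/2}.
\]
Fix $\gamma\in(0,1)$ such that $\theta<a-2\gamma$ and $\lim\alpha_i>a+2\gamma$ for $i>m$. A pair of points is \emph{low} if its inner product is at most $\theta$, and \emph{neutral} if its inner product is one of $\alpha_1,\dots,\alpha_m$. Let $\Gamma(x)$ consist of $x$ and all points forming a non-neutral pair with $x$. For fixed $\eta>0$, at most $k-m$ of the allowed values exceed $a+\eta/2$. So Lemma \ref{lem:cap} gives
\begin{equation}\label{eq:cap}
Y\subseteq S,\quad\mu(Y)\ge a+\eta\quad\Longrightarrow\quad|Y|=O(D).
\end{equation}

In a block $B$ with centre $c$ we write $\hat v=v-c$. Then
\begin{equation}\label{eq:hat}
\ip{\hat v}{\hat w}\approx\ip vw-a\qquad(v,w\in\conv B).
\end{equation}
In particular $\mu(B)\ge a-o(1)$, so $|B|=O(d^k)$ by Lemma \ref{lem:cap}.

\begin{lemma}[Concentration]\label{lem:conc}
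Let $B$ be a block with centre $c$, let $\eps>0$ be fixed and let $|w|=O(1)$. Then $|\ip w{y-c}|<\eps$ for all but $O(D)$ points $y\in B$. In particular $|\Gamma(x)|=O(D)$ for all $x\in B$.
\end{lemma}

\begin{proof}
Split the exceptional points by the sign of $\ip w{\hat y}$. A vector $v$ in the convex hull of either part has $|\hat v|\ge\eps/|w|$, and $|v|^2\approx a+|\hat v|^2$. Now use \eqref{eq:cap}. For the last statement take $w=x$ and $\eps=\gamma$.
\end{proof}

\begin{lemma}[Finding a block]\label{lem:find}
Let $S$ be a $k$-system with $|S|=\Omega(d^k)$ and $\mu(S)\ge\tau$ for some fixed $\tau>\theta$. Then there is $Y\subseteq S$ with $|Y|=\Omega(d^k)$ whose mean $u$ satisfies $|\ip yu-a|\le\eps_0$ for all $y\in Y$. In particular $Y$ is a block with centre $u$.
\end{lemma}

\begin{proof}
Fix $t$ with $2/t<\min(\tau-\theta,\gamma^2/4)$. Apply (F3) with the colours ``low'', $\alpha_1,\dots,\alpha_k$, and let $z$ be the mean of $X$. As $|z|^2\ge\tau$, the colour is not ``low''. So it is some $\alpha=\alpha_i$, and \eqref{eq:z} holds. For $v\in\conv Y$ we get
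\[
|v|^2=|v-z|^2+2\alpha-|z|^2\ge|v-z|^2+\alpha-\gamma^2/4 .
\]
If $i>m$, then $\mu(Y)\ge a+\gamma$, which contradicts \eqref{eq:cap} for large $d$. So $i\le m$.

Let $x\in Y$. Each $y\ne x$ in $\Gamma(x)\cap Y$ has $|\ip x{y-z}|\ge\gamma$. Split these points by the sign of $\ip x{y-z}$. By the displayed inequality each part has $\mu\ge a+\gamma^2/2$, and so has size $O(D)$. Thus $x$ forms a neutral pair with all but an $O(1/d)$ fraction of $Y$. Averaging over $Y$ gives $|\ip xu-a|\le\eps_0$. Averaging over $x$ then gives $|u|^2\approx a$.
\end{proof}

\begin{lemma}\label{lem:obtuse}
Fix $g>0$. Let $W$ be a set of vectors with $|v|^2\approx g$ and $\ip v{v'}\le o(1)$ for distinct $v,v'\in W$.
\begin{enumerate}
\item[(a)] If $|w|=O(1)$ and $\eps>0$ is fixed, then only $O(1)$ vectors $v\in W$ have $|\ip wv|\ge\eps$.
\item[(b)] If $v_0,\dots,v_n\in W$ are distinct, $n=O(1)$, and $\ip{v_0}{v_i}<0$ for $i\ge1$, then $\sum_{i\ge1}\ip{v_0}{v_i}^2\le g^2+o(1)$.
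\end{enumerate}
\end{lemma}

\begin{proof}
(a) Suppose that $n$ of these inner products have the same sign. Cauchy--Schwarz, applied to $w$ and the sum of the corresponding vectors, gives $n^2\eps^2\le|w|^2(ng+o(n^2))$. So $n=O(1)$.

(b) With $t_i=-\ip{v_0}{v_i}/g>0$ we have $0\le|v_0+\sum t_iv_i|^2\le g(1-\sum t_i^2)+o(1)$.
\end{proof}

\begin{lemma}[Decomposition]\label{lem:decomp}
Let $C$ be a $k$-system with $\theta=-\beta<0$. Along a subsequence, all but $o(d^k)$ points of $C$ are covered by blocks $B_1,\dots,B_p\subseteq C$ of size $\Omega(d^k)$ whose centres satisfy $\ip{c_i}{c_j}\le-\beta+o(1)$ for $i\ne j$. Here $0\le p\le1+a/\beta$.
\end{lemma}

\begin{proof}
Any $p$ blocks with such centres satisfy $0\le|\sum c_i|^2\le pa-p(p-1)\beta+o(1)$, so $p\le1+a/\beta$. Choose a subsequence and a family of blocks of size $\Omega(d^k)$ with such centres so that $p$ is as large as possible.

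For fixed $\eps>0$ let $C_\eps$ be the set of $x\in C$ with $|\ip x{c_i}-a|>\eps$ for all $i$. We claim that $|C_\eps|=o(d^k)$. If not, then along a further subsequence Lemma \ref{lem:find}, with $\tau=0$, gives a block $B\subseteq C_\eps$ of size $\Omega(d^k)$. Let $c$ be its centre. By Lemma \ref{lem:conc} there are $x\in B$ and then $y\in B_i\setminus\{x\}$ with
$\ip c{c_i}\approx\ip x{c_i}\approx\ip xy$.
By Cauchy--Schwarz, $\ip c{c_i}\le a+o(1)$. As $x\in C_\eps$, it follows that $\ip xy\le a-\eps+o(1)$. So the pair $x,y$ is low, and $\ip c{c_i}\le-\beta+o(1)$. This holds for every $i$, contrary to the maximality of $p$.

The claim remains true if $\eps$ tends to $0$ slowly enough. For such an $\eps$, add to $B_i$ all $x\in C$ with $|\ip x{c_i}-a|\le\eps$.
\end{proof}

\section{The structure of a block}

In this section $B$ is a block of a $k$-system. Put
\[
Q(t)=\prod_{i=1}^m(t-\alpha_i),\qquad K(x,y)=Q(\ip xy)\quad(x,y\in B).
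\]
Then $\rank K\le\binom{d+m}m$ and $K(x,y)\approx\ip{\hat x}{\hat y}^m$. Moreover $K(x,y)$ is exactly $0$ for $y\notin\Gamma(x)$, so
\begin{equation}\label{eq:row}
\sum_{y\in B}|K(x,y)|=O(D)\qquad(x\in B).
\end{equation}

\subsection{Degenerate cases}

\begin{lemma}\label{lem:single}
If $m=k$, then $|B|\le(2+o(1))\binom dk$. If in addition $2a-1>\theta$, then $|B|\le\binom{d+k}k$.
\end{lemma}

\begin{proof}
By \eqref{eq:hat}, $\ip xy\ge a-b-o(1)=2a-1-o(1)$ for $x,y\in B$. If $2a-1>\theta$, there are no low pairs and (F1) applies. Otherwise $b>0$. Since $|\Gamma(x)|=O(1)$, Lemma \ref{lem:obtuse}(b) for the vectors $\hat x$ gives
\[
\sum_yK(x,y)^2\le b^{2k}+b^{2k-2}\sum_{y\in\Gamma(x)\setminus\{x\}}\ip{\hat x}{\hat y}^2+o(1)\le2b^{2k}+o(1).
\]
As $K(x,x)\approx b^k$, (F2) gives $|B|\le(2+o(1))\rank K$.
\end{proof}

When $m<k$, put $a'=\lim\alpha_{m+1}$ and $g=a'-a>2\gamma$. Every subset of $B$ is then also a $(k-m)$-system, with values $\alpha_{m+1},\dots,\alpha_k$ and any fixed threshold $\theta'\in(a,a')$. We call it a \emph{sub-block} if it is a block in this sense. That is, it has a centre $u$ with $|u|^2\approx a'$ and $\ip yu\approx a'$ for all its points $y$. For a sub-block, the number of exceptional points in Lemma \ref{lem:conc} is $O(D/d)$. Hats always refer to the centre of $B$.

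\begin{lemma}\label{lem:sub}
Suppose that $m<k$, $x\in B$, $Z\subseteq\Gamma(x)$ and $|Z|=\Omega(D)$. Then there is a sub-block $Y\subseteq Z$ of size $\Omega(D)$ whose mean $u$ satisfies $|\ip{\hat x}{\hat u}|\ge\gamma$ and $|\ip yu-a'|\le\eps_0$ for all $y\in Y$.
\end{lemma}

\begin{proof}
All $y\in Z\setminus\{x\}$ have $|\ip{\hat x}{\hat y}|\ge\gamma$. Let $Z'$ be the larger of the two sign classes. Every $v\in\conv Z'$ has $|\ip{\hat x}{\hat v}|\ge\gamma$, so $|\hat v|\ge\gamma/2$. Hence $\mu(Z')\ge a+\gamma^2/5$. Apply Lemma \ref{lem:find} to $Z'$ as a $(k-m)$-system with threshold $\theta'=a+\gamma^2/6$.
\end{proof}

\begin{lemma}\label{lem:one}
If $m<k$ and $\lim\alpha_k=1$, then $|B|=o(d^k)$.
\end{lemma}

\begin{proof}
We use induction on $k$; for $k=1$ the statement is vacuous. Suppose that $|B|=\Omega(d^k)$ along a subsequence.

First let $a'<1$. A maximal set of pairwise neutral points has size $O(d^m)$ by (F1), and the sets $\Gamma(x)$ of its points cover $B$. So some $\Gamma(x)$ has size $\Omega(D)$. Lemma \ref{lem:sub} gives a sub-block of size $\Omega(d^{k-m})$. As $a'<1=\lim\alpha_k$, this contradicts the induction hypothesis.

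Now let $a'=1$. Then $\ip xy\ge\alpha_{m+1}$ is an equivalence relation on $B$, and its classes have diameter $o(1)$. So the pairs between two classes are all low or all neutral. Lemma \ref{lem:cap}, applied to a set of representatives, shows that there are $O(d^m)$ classes. Each lies in some $\Gamma(x)$, and so has size $O(D)$. Therefore $\Omega(d^m)$ classes have size $\Omega(D)$. As $|\Gamma(x)|=O(D)$, each of these classes forms low pairs with only $O(1)$ of the others. So we can select $\Omega(d^m)$ of them with only neutral pairs between different classes.

Fix any $t$. Since $D\to\infty$, by (F3) each selected class contains $t$ points with a common inner product $\alpha_j$, where $j>m$. On all these points $K$ is block diagonal. Each diagonal block has the form $(Q(1)-Q(\alpha_j))I+Q(\alpha_j)J$, where $J$ is the all-ones matrix. It is nonsingular because $0<Q(\alpha_j)<Q(1)$. Thus $\rank K\ge t\cdot\Omega(d^m)$, with an implied constant independent of $t$. For large $t$ this is a contradiction.
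\end{proof}

\subsection{The structure theorem}

\begin{theorem}\label{thm:structure}
Let $B$ be a block with $m<k$ and $|B|=\Omega(d^k)$. Then $m=1$, and $r=b/g$ is an integer with $r\ge k$. Moreover there are a set $U\subseteq\conv B$, a graph $F$ on $U$ of maximum degree $O(1)$, and a set $B_0\subseteq B$ with $|B\setminus B_0|=o(d^k)$, with the following properties.
\begin{enumerate}
\item[(i)] $|\hat u|^2\approx g$ for $u\in U$. For distinct non-adjacent $u,v$ we have $\ip{\hat u}{\hat v}\approx0$. For adjacent $u,v$, the number $a+\ip{\hat u}{\hat v}$ is within $o(1)$ of the inner product of a low pair of $B$.
\item[(ii)] Each $x\in B_0$ satisfies $\hat x\approx\sum_{v\in V(x)}\hat v$ for an independent set $V(x)$ of $F$ of size $r$. The sets $V(x)$ are distinct.
\item[(iii)] For each $u\in U$, the set $\{x\in B_0:u\in V(x)\}$ is contained in a sub-block $S_u$.
\item[(iv)] Put $s(u)=g^{-2}\sum_{v\sim u}\ip{\hat u}{\hat v}^2$, and let $\bar s$ be the average of $s(u)$ over $U$. Then $s(u)\le1+o(1)$ and $|U|\le(1+\bar s+o(1))d\le(2+o(1))d$.
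\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma \ref{lem:one}, $\lim\alpha_k<1$. In particular $g<b$.

\medskip\noindent\emph{Step 1: atoms.}
Call $Y\subseteq B$ \emph{coherent} if $|Y|\ge D/\sqrt d$ and its mean $u$ satisfies $|\ip yu-a'|\le\eps_0$ for all $y\in Y$. Such a set is a sub-block with centre $u$, and $|\hat u|^2\approx g$. By Lemma \ref{lem:conc}, for $|w|=O(1)$ and fixed $\eps>0$,
\begin{equation}\label{eq:coh}
|\ip w{y-u}|<\eps\quad\text{for all but }O(D/d)=o(|Y|)\text{ points }y\in Y.
\end{equation}
Let $u$ be the mean of a coherent set, and let $v$ be a point of $B$ or the mean of a coherent set. Applying \eqref{eq:coh} once or twice shows that
\begin{equation}\label{eq:near}
a+\ip{\hat u}{\hat v}\approx\ip uv\approx\ip xy\quad\text{for some distinct }x,y\in B.
\end{equation}
So $\ip{\hat u}{\hat v}$ is at most $-2\gamma$, or is $o(1)$, or is at least $g-o(1)$. Call $u$ and $v$ \emph{linked} if $|\ip{\hat u}{\hat v}|\ge\gamma$. Unlinked pairs have $\ip{\hat u}{\hat v}\approx0$. Hence there is $\eps_1=o(1)$ such that $|\ip uv-\alpha_1|\le\eps_1$ for all unlinked pairs. Put $\delta=\sqrt{\eps_1}+d^{-1/2}$.

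An \emph{atom} is the mean $u$ of a coherent set of size at least $\delta D$. For each atom choose one such set $Y_u$. Let $U$ be a maximal set of atoms with $\ip{\hat u}{\hat v}\le g/2$ for distinct $u,v\in U$. By the trichotomy above, these inner products are at most $o(1)$, and every atom is within $o(1)$ of a member of $U$. Let $F$ join the linked pairs of distinct members of $U$. Then (i) holds. By Lemma \ref{lem:obtuse}, $F$ has bounded degree, $s(u)\le1+o(1)$, and for $x\in B$ the set $U(x)$ of members of $U$ linked to $x$ has size $O(1)$.

Fix $\kappa\in(0,\gamma)$ smaller than the distance from $a'$ to each limit $\lim\alpha_i$ other than $a'$. For $x\in B$ and $u\in U$ put
\[
V(x)=\{v\in U:|\ip{\hat x}{\hat v}-g|\le\kappa\}\subseteq U(x),\qquad S_u=\{x\in B:u\in V(x)\}.
\]
By \eqref{eq:near}, in fact $\ip{\hat x}{\hat v}\approx g$ for $v\in V(x)$. So $S_u$ is a sub-block with centre $u$, and it contains $Y_u$. This will give (iii).

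\medskip\noindent\emph{Step 2: a residual matrix with small trace.}
For $v\in U$ and $y\in B$ let $K_v(y)$ be the average of $K(z,y)$ over $z\in Y_v$. By \eqref{eq:coh}, $K_v(y)\approx\ip{\hat v}{\hat y}^m$. Define
\[
R(x,y)=K(x,y)-\sum_{v\in V(x)}K_v(y)\qquad(x,y\in B).
\]
The rows of $R$ are linear combinations of rows of $K$, so $\rank R=O(d^m)$. The entries of $R$ are $O(1)$, and $\sum_{x,y}|R(x,y)|=O(|B|D)$ by \eqref{eq:row}. Also
\begin{equation}\label{eq:R}
R(x,y)\approx\ip{\hat x}{\hat y}^m-\sum_{v\in V(x)\cap U(y)}\ip{\hat v}{\hat y}^m .
\end{equation}

We claim that, for fixed $\eps>0$ and each $y\in B$, only $o(D)$ points $x$ have $|R(x,y)|\ge\eps$. Let $T=\bigcup_{v\in U(y)}S_v$. There are three kinds of points $x$.

First, if $x\notin T\cup\Gamma(y)$, then $R(x,y)\approx0$ by \eqref{eq:R}.

Second, $|\Gamma(y)\setminus T|=o(D)$. Otherwise, along a subsequence, Lemma \ref{lem:sub} gives a coherent set $Y\subseteq\Gamma(y)\setminus T$ of size $\Omega(D)$ whose mean $u$ is linked to $y$. As $\delta=o(1)$, the vector $u$ is an atom. Take $v\in U$ with $v\approx u$. Then $|\ip{\hat v}{\hat y}|\ge\gamma-o(1)$, so $v\in U(y)$ by the trichotomy. Also $Y\subseteq S_v$. Hence $Y\subseteq T$, a contradiction.

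Third, let $v\in U(y)$ and fix a small $\eps'>0$. By Lemma \ref{lem:conc}, all but $O(D/d)$ points $x\in S_v$ satisfy $|\ip w{\hat x-\hat v}|<\eps'$ for $w=\hat y$ and for $w=\hat u$ with $u\in U(y)$. For such $x$ we have $\ip{\hat x}{\hat u}\le\eps'+o(1)$ for all $u\in U(y)\setminus\{v\}$. So $V(x)\cap U(y)=\{v\}$, and \eqref{eq:R} gives $|R(x,y)|\le O(\eps')+o(1)<\eps$. As $|U(y)|=O(1)$, the claim follows.

By the claim, $\sum_{x,y}R(x,y)^2\le\eps\sum_{x,y}|R(x,y)|+o(|B|D)$ for every fixed $\eps>0$. So this sum of squares is $o(|B|D)$. Now (F2) gives $(\tr R)^2=o(d^m|B|D)$, that is,
\begin{equation}\label{eq:trace}
\tr R=o(d^k).
\end{equation}

\medskip\noindent\emph{Step 3: most points are sums of atoms.}
For $x\in B$ we have
\begin{equation}\label{eq:res}
0\le\Bigl|\hat x-\sum_{v\in V(x)}\hat v\Bigr|^2\approx b-|V(x)|g+\sum_{\substack{u,v\in V(x)\\u\ne v}}\ip{\hat u}{\hat v}.
\end{equation}
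Each term of the last sum is at most $o(1)$. As $|V(x)|$ is an integer and $b/g$ is fixed, $|V(x)|\le b/g$.

By \eqref{eq:R}, $R(x,x)\approx\rho(x):=b^m-|V(x)|g^m$. Since $g<b$, we have $\rho(x)\ge0$, with equality only if $m=1$ and $|V(x)|=b/g$. The values of $\rho$ lie in a fixed finite set. So by \eqref{eq:trace} the set $B_0=\{x:\rho(x)=0\}$ contains all but $o(d^k)$ points of $B$. In particular it is nonempty, so $m=1$ and $r=b/g$ is an integer.

For $x\in B_0$, \eqref{eq:res} shows that $V(x)$ is independent and that $\hat x\approx\sum_{v\in V(x)}\hat v$. Distinct points of $B$ are at distance $\Omega(1)$, since $\lim\alpha_k<1$. So the sets $V(x)$, $x\in B_0$, are distinct. This proves (ii).

\medskip\noindent\emph{Step 4: counting atoms.}
Let $H(u,v)=\ip uv-\alpha_1$ for $u,v\in U$. This matrix has rank at most $d+1$. As $m=1$, the entry $H(u,v)$ is the average of $K$ over $Y_u\times Y_v$. Each point of $B$ lies in $O(1)$ of the sets $Y_v$, because $Y_v\subseteq S_v$. So \eqref{eq:row} gives
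\[
\sum_{v\in U}|H(u,v)|\le\frac1{\delta D}\max_{y\in B}\sum_{v\in U}\sum_{z\in Y_v}|K(y,z)|=O(1/\delta).
\]
Hence the $v$ not linked to $u$ contribute $O(\eps_1/\delta)=o(1)$ to $\sum_vH(u,v)^2$. Therefore $\sum_vH(u,v)^2\approx g^2(1+s(u))$, while $H(u,u)\approx g$. Now (F2) gives (iv). Finally $\Omega(d^k)=|B_0|\le|U|^r=O(d^r)$, so $r\ge k$.
\end{proof}

In the setting of the theorem, counting the pairs $(x,u)$ with $x\in B_0$ and $u\in V(x)$ gives
\begin{equation}\label{eq:count}
|B|\le\frac{|U|}r\max_{u\in U}|S_u|+o(d^k).
\end{equation}

\begin{corollary}\label{cor:block}
Every block of a $k$-system has size at most $(2^k+o(1))\binom dk$. If $m<k$ and $a-g>\theta$, it has size at most $(1+o(1))\binom dk$.
\end{corollary}

\begin{proof}
It suffices to consider subsequences along which $|B|=\Omega(d^k)$. We prove the first statement by induction on $k$. Lemma \ref{lem:single} covers the case $m=k$, which includes $k=1$. If $m<k$, then each $S_u$ is a block of a $(k-1)$-system, so \eqref{eq:count} gives
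\[
|B|\le(1+o(1))\frac{2d}k\,2^{k-1}\binom d{k-1}=(2^k+o(1))\binom dk.
\]
For the second statement, note that $a+\ip{\hat u}{\hat v}\ge a-g-o(1)$ for $u,v\in U$. So $F$ has no edges, by (i). By (ii), $\ip{\hat x}{\hat y}\ge-o(1)$ for $x,y\in B_0$. Thus $B_0$ has no low pairs, and (F1) applies.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

Put $q=1+1/\beta>2$.

\subsection{Lower bounds}\label{sec:lower}

Both constructions place copies of one configuration at the vertices of a regular simplex; compare \cite{BDKS,LSZ}.

Let $p=\lceil1/\beta\rceil\ge2$, and let $s_1,\dots,s_p\in\R^{p-1}$ be unit vectors with pairwise inner products $-1/(p-1)<-\beta$. Take all vectors $(\sqrt{1-\eps}\,s_i,\sqrt{\eps/k}\,z)$, where $z\in\{0,1\}^{d-p+1}$ has exactly $k$ nonzero entries. Distinct vectors with the same $i$ have one of $k$ inner products. For small $\eps>0$, vectors with different $i$ have inner product at most $-\beta$. This code has $(p+o(1))\binom dk$ points.

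Now let $p$ be a positive integer with $p\le q/(k+1)$. Take $s_1,\dots,s_p\in\R^{p-1}$ with $|s_i|^2=1-1/p$ and pairwise inner products $-1/p$. Consider all vectors $(s_i,z)$, where $z\in\{0,\pm1\}^{d-p+1}$ has exactly $k$ nonzero entries. They have squared length $k+1-1/p$. The inner product of two distinct ones is $j-1/p$ for an integer $j\le k$. After normalisation it becomes
\[
\frac{jp-1}{(k+1)p-1}.
\]
This is at most $-\beta$ for $j\le0$, and $j=1,\dots,k$ give $k$ further values. This code has $(2^kp+o(1))\binom dk$ points.

\subsection{Upper bound}

We use the following observation twice. If $q$ is an integer and $x_1,\dots,x_q$ are unit vectors with pairwise inner products at most $-\beta$, then $0\le|\sum x_i|^2\le q-q(q-1)\beta=0$. Hence
\begin{equation}\label{eq:simplex}
\sum_ix_i=0\qquad\text{and}\qquad\ip{x_i}{x_j}=-\beta\quad(i\ne j).
\end{equation}

Take a sequence of extremal codes $C$ along which $|C|/\binom dk$ tends to $\lambda=\limsup N_{k,\beta}(d)/\binom dk$. We may assume that $A=\{\alpha_1<\dots<\alpha_k\}\subset[-1,1)$ and that each $\alpha_i$ converges. If $\lim\alpha_1<0$, then $|C|=O(d^{k-1})$ by \eqref{eq:KS} with a smaller $\beta$. So we may assume that $C$ is a $k$-system with $\theta=-\beta$. Take blocks $B_1,\dots,B_p$ as in Lemma \ref{lem:decomp}. We may assume $p\ge1$, and we have $p\le1+a/\beta\le q$.

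In fact $p<q$, and so
\begin{equation}\label{eq:p}
p\le\lceil1/\beta\rceil.
\end{equation}
Indeed, if $p=q$ then $a=1$, so $x\approx c_i$ for $x\in B_i$. All pairs from different blocks are then low. By \eqref{eq:simplex}, any choice of one point from each block has sum zero. This is impossible, as $|B_1|\ge2$.

\medskip\noindent\emph{Case 1: $m<k$.}
If $a-g>-\beta$, then $\lambda\le p$ by Corollary \ref{cor:block}, and \eqref{eq:p} finishes the proof. Otherwise $a+\beta\le g\le(1-a)/k$ by Theorem \ref{thm:structure}. This gives $(k+1)(a+\beta)\le1+\beta$, so $p\le q/(k+1)$. By Corollary \ref{cor:block}, $\lambda\le2^k\lfloor q/(k+1)\rfloor$.

\medskip\noindent\emph{Case 2: $m=k$.}
If $2a-1>-\beta$, then $\lambda\le p$ by Lemma \ref{lem:single}, and again we are done. Otherwise $a\le(1-\beta)/2$. Then $p\le q/2$, and $\lambda\le2p$ by Lemma \ref{lem:single}. This suffices if $k=1$. It also suffices if $2p<q$, since then $2p\le\lceil1/\beta\rceil$.

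It remains to treat $k\ge2$ and $2p=q$. Then $p\ge2$ and $a=(1-\beta)/2$. We show that $\lambda\le2p-1=1/\beta$.

A low pair $x,y$ in $B_i$ has $|x+y-2c_i|^2\le2(1-a)-2(\beta+a)+o(1)=o(1)$. Distinct points are at distance $\Omega(1)$, so the set $P_i$ of low pairs in $B_i$ is a matching. Deleting one point of each pair and using (F1), we get
\begin{equation}\label{eq:match}
|B_i|\le\binom{d+k}k+|P_i|.
\end{equation}
If some $|P_i|$ is $o(d^k)$ along a subsequence, we are done. So assume that all $|P_i|=\Omega(d^k)$.

Here $D=1$. By Lemma \ref{lem:conc}, after deleting $O(1)$ points we have $\ip x{c_j}\le-\beta/2$ for all $x\in B_i$ and $j\ne i$. By the same lemma, each $x\in B_i$ then has inner product at most $-\beta/4$, and hence forms a low pair, with all but $O(1)$ points of $B_j$. Call $e\in P_i$ and $e'\in P_j$, where $i\ne j$, \emph{compatible} if all four pairs between them are low. Each $e$ is incompatible with only $O(1)$ others. So any compatible $e_1\in P_1$ and $e_2\in P_2$ extend greedily to pairwise compatible $e_i\in P_i$, $1\le i\le p$. These contain $2p=q$ points. By \eqref{eq:simplex}, all inner products between $e_1$ and $e_2$ are exactly $-\beta$.

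For $i=1,2$ let $X_i$ consist of one point from each pair in $P_i$. It is an $A$-code. Let $d_1$ be the dimension of the span of $X_1$, and choose a basis of this span inside $X_1$. All but $O(d)$ points of $X_2$ have inner product $-\beta$ with every basis vector. These points lie in an affine subspace of dimension $d-d_1$, and so in a linear subspace of dimension $d-d_1+1$. By (F1), and since $k\ge2$,
\[
|P_1|+|P_2|\le\binom{d_1+k}k+\binom{d-d_1+1+k}k+O(d)\le(1+o(1))\binom dk.
\]
By \eqref{eq:match}, $|B_1|+|B_2|\le(3+o(1))\binom dk$. Hence $\lambda\le3+2(p-2)=2p-1$. \qed

\section{Proof of Theorem \ref{thm:fixed}}

A sequence of $L$-codes is now a $k$-system with $a=\alpha_1$, $m=1<k$ and $g=g_1$.

Suppose that $N_L(d)$ is not $o(d^k)$. By Lemma \ref{lem:find} there is a block of size $\Omega(d^k)$ along a subsequence. Apply Theorem \ref{thm:structure}, and let $\Delta=O(1)$ be the maximum degree of $F$. Mark each vertex of $F$ independently with probability $1/2$, and let $I$ be the set of marked vertices with no marked neighbour. The set $I$ is independent, and it contains any given independent $r$-set with probability at least $2^{-r(\Delta+1)}$. So we can choose $I$ such that $\Omega(d^k)$ points $x\in B_0$ have $V(x)\subseteq I$. For two such points,
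\[
\ip xy\approx\alpha_1+g_1|V(x)\cap V(y)|.
\]
Such a pair is not low. So both sides lie in fixed finite sets, and they are equal.

We have found $\Omega(d^k)$ subsets of size $r$ in a set of size $O(d)$, with intersection sizes among the numbers $l_i=(\alpha_i-\alpha_1)/g_1$, $1\le i\le k$. By (F4), all $k$ of these numbers are integers and $(l_2-l_1)\mid\dots\mid(r-l_k)$. These differences are $g_1/g_1,\dots,g_k/g_1$. Hence each $g_{i+1}/g_i$ is an integer.

Next, when the $\alpha_i$ are fixed, every block has size at most
\[
(2d)^k\prod_{i=1}^k\frac{g_i}{1-\alpha_i}+o(d^k).
\]
For $k=1$ this is Lemma \ref{lem:single}. For $k\ge2$ it follows by induction from \eqref{eq:count}, because $|U|\le(2+o(1))d$, $1/r=g_1/(1-\alpha_1)$, and $S_u$ is a block for the values $\alpha_2,\dots,\alpha_k$. Lemma \ref{lem:decomp} now gives the first bound of the theorem.

The divisibility conditions imply $g_1\le\dots\le g_k$. So $1-\alpha_i\ge(k-i+1)g_i$, and the product is at most $1/k!$. This gives the second bound. It is attained by the second construction of Section \ref{sec:lower} with $\beta=1/((k+1)p-1)$, for which $\alpha_1=(p-1)\beta$. \qed

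\section{Proof of Theorem \ref{thm:lines}}

Consider a sequence of systems of at least $(2^k-o(1))\binom dk$ lines with the given angles. We show that $\alpha_i=(2i-1)/(2k+1)$ for all $i$, which proves (b). We then show that, if each system has at least $M_k(d)$ lines, then along a subsequence the systems are isometric to the one spanned by $Z_k(d)$. Applied to a hypothetical infinite sequence of counterexamples, this proves (a).

\medskip\noindent\emph{Step 1: the angles.}
Let $C$ contain both unit vectors of every line, and let $\beta$ be the least positive $\alpha_i$. Then $C$ is a $k$-system with $\theta=-\beta$ and $|C|\ge(2^{k+1}-o(1))\binom dk$. Lemma \ref{lem:decomp} gives at most one block if $\alpha_1=0$, and at most two otherwise. By Corollary \ref{cor:block}, we have $\alpha_1>0$ and there is a block $B$ of size $(2^k+o(1))\binom dk$.

Apply Theorem \ref{thm:structure} to $B$. By Corollary \ref{cor:block}, $|S_u|\le(2^{k-1}+o(1))\binom d{k-1}$. So \eqref{eq:count} and (iv) force
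\[
r=k,\qquad|U|=(2+o(1))d,\qquad\bar s\approx1.
\]
By Theorem \ref{thm:fixed}, each gap $g_i$ is at least $g=g_1$. The gaps sum to $1-\alpha_1=kg$, so they all equal $g$.

Let $uv$ be an edge of $F$. By (i), $\alpha_1+\ip{\hat u}{\hat v}$ is within $o(1)$ of one of $-\alpha_1,\dots,-\alpha_k,-1$. It is also at least $\alpha_1-g-o(1)$, and $\alpha_1-g>-\alpha_2$. Hence
\[
\ip{\hat u}{\hat v}\approx-\sigma g,\qquad\text{where }\sigma=2\alpha_1/g.
\]
Thus $s(u)\approx\sigma^2\deg u$. Since $s(u)\le1+o(1)$ and $\bar s\approx1$, the number $\Delta=\sigma^{-2}$ is an integer, and all but $o(d)$ vertices have degree $\Delta$. As the degrees are bounded, some edge $uv$ has both ends of degree $\Delta$.

Put $w=\hat u+\sigma\sum_{u'\sim u}\hat u'$. Then $|w|^2\approx-2\sigma^3g\,h$, where $h$ is the number of edges among the neighbours of $u$. So $h=0$ and $w\approx0$. A neighbour $v'\ne u$ of $v$ would be non-adjacent to $u$, and would satisfy $\ip w{\hat v'}\le-\sigma^2g+o(1)$. This is impossible, so $\Delta=1$ and $\sigma=1$. Therefore $g=2\alpha_1$. Now $1=\alpha_1+kg$ gives $\alpha_i=(2i-1)/(2k+1)$ for all $i$.

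\medskip\noindent\emph{Step 2: exact coordinates.}
Put $X=\sqrt{2k+1}\,C$. All inner products in $X$, including the squared lengths, are odd integers.

Since $\sigma=1$ and $s(u)\le1+o(1)$, the graph $F$ is a matching. It covers all but $o(d)$ vertices, so it has $N=(1+o(1))d$ components. Let $f,e_1,\dots,e_N$ be an orthonormal basis of an auxiliary space. Label the vertices of the $i$th component by $e_i$ and $-e_i$, or just by $e_i$ if the component is a single vertex. For $x\in B_0$ let $z_x$ be the sum of the labels of $V(x)$. It is a $\{0,\pm1\}$-vector with exactly $k$ nonzero entries. By (i) and (ii),
\[
(2k+1)\ip xy\approx1+2\ip{z_x}{z_y}=\ip{f+\sqrt2z_x}{f+\sqrt2z_y}\qquad(x,y\in B_0).
\]
Both sides are integers, so they are equal. We may therefore identify $\sqrt{2k+1}\,x$ with $f+\sqrt2z_x$, by a linear isometry between the spans of these two families.

The set $E=\{z_x:x\in B_0\}$ contains all but an $o(1)$ fraction of the $2^k\binom Nk$ vectors in $\{0,\pm1\}^N$ with $k$ nonzero entries. By averaging, there are a vector $\zeta$ with $k-1$ nonzero entries and a set $I$ of $(1-o(1))N$ indices such that both $\zeta+e_i$ and $\zeta-e_i$ lie in $E$ for all $i\in I$. By the density of $E$, some $z^*\in E$ is supported in $I$. Hence the vectors $e_i$ with $i\in I$, and also $f$, lie in the span of $X$.

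For $x\in X$ and $i\in I$ put $\xi_i=\ip x{e_i}/\sqrt2$. For $i,j\in I$, possibly equal, $\sqrt2(e_i\pm e_j)$ is a difference of two members of $X$. Its inner product with $x$ is even, so $\xi_i\pm\xi_j\in\Z$. Thus the $\xi_i$ all lie in $\Z$ or all lie in $\Z+\frac12$. The second option is excluded by $2\sum\xi_i^2\le2k+1$. Since $\ip x{f+\sqrt2z^*}$ is odd, it follows that $\ip xf$ is an odd integer.

We have shown that $\R^d$ contains an orthonormal system $f,e_1,\dots,e_n$ with $n=(1-o(1))d$ such that
\begin{equation}\label{eq:frame}
\ip xf\in2\Z+1\quad\text{and}\quad\ip x{e_i}\in\sqrt2\,\Z\qquad(x\in X,\ 1\le i\le n).
\end{equation}

\medskip\noindent\emph{Step 3: the exact count.}
Choose a system satisfying \eqref{eq:frame} with $n$ as large as possible. Its orthogonal complement has dimension $t=d-1-n=o(d)$. Write each $x\in X$ as
\[
x=z_0f+\sqrt2\sum_{i=1}^nz_ie_i+\sqrt2\,w_x,
\]
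where $z_0$ is odd, the $z_i$ are integers, and $w_x$ lies in the orthogonal complement. Since $\ip xy$ is odd, $\ip{w_x}{w_y}\in\Z$ for all $x,y\in X$. If $|w_x|=1$ for some $x$, we could extend the system by $e_{n+1}=w_x$. So $|w_x|^2\in\{0,2,3,\dots,k\}$.

At most $2M_k(n+1)$ points have $w_x=0$. For $2\le j\le k$, the distinct vectors $w_x$ of squared length $j$ form, after scaling, a $([-1,-\frac1j]\cup\{0,\frac1j,\dots,\frac{j-1}j\})$-code in $\R^t$. By \eqref{eq:KS} there are $O(t^j)$ of them. Each arises from $O(d^{k-j})$ points $x$, because $\sum_{i\ge1}z_i^2\le k-j$. Hence the number of lines satisfies
\[
|X|/2\le M_k(n+1)+O(t^2d^{k-2}).
\]
On the other hand $M_k(d)\ge M_k(n+1)+t\binom n{k-1}$, as one sees by counting members of $Z_k(d)$ that use exactly one of the last $t$ coordinates. Since $t=o(d)$, the inequality $|X|/2\ge M_k(d)$ forces $t=0$. Then $X\subseteq Z_k(d)$ in the basis $f,e_1,\dots,e_{d-1}$, and so $X=Z_k(d)$. \qed

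\end{document}
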